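\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\hat}{\widehat}

\title{\bf Testing Overidentifying Restrictions with More Covariates than Observations and No Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how well instrument validity can be tested when there are more covariates than observations and nothing is sparse. There are $\tau n$ covariates, $\tau>1$. Their coefficients may be dense, and their covariance matrix is known only to have eigenvalues in $[1/\kappa,1]$. We show that the minimax detection boundary is $n^{-\omega/2}$ up to logarithmic factors, where $\omega=\omega(\tau,\kappa)\in(0,1)$ is an explicit ratio of elliptic integrals. The same rate is minimax for estimating the treatment effect, a single regression coefficient, and the residual variance. Thus a polynomial rate is attainable for all $\tau,\kappa>1$, and the root-$n$ rate for none. The optimal test extrapolates ridge regression from complex penalties to penalty zero. It is robust to heteroskedasticity and weak instruments, and it allows more instruments than observations. The lower bound comes from a prior under which the outcome is exactly Gaussian given the covariates.
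\end{abstract}

\section{Introduction}

An instrumental variable (IV) analysis rests on exclusion restrictions, and these are often plausible only after conditioning on many covariates. Consider, for $i=1,\dots,n$, the model
\begin{equation}\label{model}
\begin{aligned}
Y_i&=D_i\beta+X_i^\top\varphi+Z_i^\top\pi+e_i, &\qquad \E(e_i\mid X_i,Z_i)&=0,\\
D_i&=X_i^\top\psi+Z_i^\top\gamma+\varepsilon_{i,D}, & \E(\varepsilon_{i,D}\mid X_i,Z_i)&=0,
\end{aligned}
\end{equation}
with outcome $Y_i$, endogenous treatment $D_i$, covariates $X_i\in\R^{p_x}$ and instruments $Z_i\in\R^{p_z}$. The hypothesis that the instruments are valid is
\[
\mathbb H_0:\ \pi=0 .
\]

The tests of Sargan (1958) and Hansen (1982) remove the covariates by least squares and then look for correlation between the instruments and the residual. When $p_x>n$, least squares leaves no residual. Fan, Guo and Mei (2022) use the debiased Lasso instead, and their maximum test detects violations of order $\sqrt{\log p_z/n}$. They require strong instruments, an approximately sparse precision matrix, and coefficient vectors with $o(n^{1/3})$ nonzero entries. Sparsity can be hard to defend in applications (Koles\'ar, M\"uller and Roelsgaard, 2023). We ask what is possible, and what is not, when all three requirements are dropped.

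\subsection{Main Results and Contributions}

Let $\tau=p_x/n>1$, suppose that the eigenvalues of $\Sigma=\E X_iX_i^\top$ lie in $[1/\kappa,1]$, and put $\delta=1-1/\kappa$. Define
\begin{equation}\label{omega}
\omega=\omega(\tau,\kappa)=\int_\delta^1\frac{dx}{\sqrt{x(x-\delta)(\tau-\delta x)}}\ \bigg/\int_\delta^{\sqrt\tau}\frac{dx}{\sqrt{x(x-\delta)(\tau-\delta x)}} .
\end{equation}
Equivalently, $\omega$ is the probability that a planar Brownian motion started at the origin reaches the circle $\{w:|w-1|=\sqrt\tau\}$ before it reaches the segment $[1/\kappa,1]$. This number is the exact exponent of the problem. Our contributions are the following.

\begin{enumerate}
\item We construct an overidentification test that detects violations of size $n^{-\omega/2}$, up to a power of $\log n$ (Theorem~\ref{thm:test}). It uses no sparsity, no instrument strength and no model for the conditional variances.
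\item We prove that no test has nontrivial power uniformly against violations of size $o(n^{-\omega/2})$ (Theorem~\ref{thm:testlower}). This holds even for Gaussian data with a strong instrument.
\item We show that the same rate is minimax for the treatment effect, for one coefficient of a linear regression, and for the residual variance (Theorems~\ref{thm:upper} and~\ref{thm:lower}).
\end{enumerate}

The exponent tends to one as $\tau\downarrow1$, so inference deteriorates continuously when $p_x$ passes $n$. With twice as many covariates as observations and $\kappa=2$, the rate is about $n^{-0.39}$. On the other hand, $\omega<1$ however close $\tau$ and $\kappa$ are to one. Root-$n$ inference with $\tau>1$ therefore needs some restriction beyond eigenvalue bounds.

\subsection{Other Related Literature}

Methods for many instruments or covariates that avoid sparsity keep their number below $n$; see Chao et al.\ (2014), Koles\'ar (2018), Cattaneo, Jansson and Newey (2018), and Sunada, Matsushita and Otsu (2026). Methods for $p_x>n$ typically assume sparsity or accurately estimated nuisance functions (Belloni, Chernozhukov and Hansen, 2014; Javanmard and Montanari, 2014; Lim et al., 2026; Meng, 2026). Cai and Guo (2017) give minimax rates under sparsity. Bradic, Fan and Zhu (2022) allow dense regression coefficients when one row of the precision matrix is sparse.

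The closest work concerns functionals of dense linear models. If $\Sigma$ is known, root-$n$ estimation is possible for every fixed $\tau$ (Dicker, 2014; Chen, Liu and Mukherjee, 2024). If $\Sigma$ is unknown, Verzelen and Gassiat (2018) show that the explained variance cannot be estimated consistently when $p_x\ge n^{1+c}$. Kong and Valiant (2018) show that, for well-conditioned $\Sigma$, any fixed accuracy can be reached with a sample size slightly sublinear in $p_x$, and they give lower bounds of the same form. They combine polynomial approximation of $1/t$ with $U$-statistics related to the higher-order influence functions of Robins et al.\ (2008). These results do not identify the rate when $p_x/n$ tends to a constant greater than one. To our knowledge, neither the exponent nor the impossibility of the root-$n$ rate for all $\tau,\kappa>1$ was known.

Several of our tools are borrowed. The relation between sample and population ridge regression is a standard deterministic equivalent (Silverstein and Bai, 1995; Bai and Zhou, 2008; Hastie et al., 2022); we prove the version that we need. Estimating population quantities by contour integrals of sample resolvents is due to Mestre (2008). The role of harmonic measure in extrapolating analytic functions is classical (see Trefethen, 2020), and Polyanskiy, Suresh and Wu (2017) used complex analysis to obtain sharp exponents in another statistical problem. The new steps are to identify the extrapolation problem that governs dense regression and to construct a prior that reduces the statistical problem to it exactly.

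\medskip\noindent\textbf{Notations.} We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_\infty$ for the maximum norm. The sub-Gaussian norm is $\|U\|_{\psi_2}=\sup_{r\ge1}r^{-1/2}\|U\|_{L^r}$. The symbol $\top$ denotes transposition without conjugation, and $A-z$ means $A-zI$. Symbols without the index $i$ stack the $n$ observations. Positive constants $c,C$ may change between lines and depend only on the constants $\tau_1,\tau_2,\kappa,B$ in the assumptions below. The same is true of the meaning of ``large $n$''.

Section~\ref{sec:est} constructs the estimator and establishes its optimality. Section~\ref{sec:test} treats the test. Section~\ref{sec:num} evaluates the exponent, and Section~\ref{sec:conc} concludes. All proofs are in the Appendix.

\section{The Model and Treatment Effect Estimation}\label{sec:est}

The observations $(Y_i,D_i,X_i,Z_i)$ are independent and identically distributed. The conditional variances of the errors may be arbitrary functions of $(X_i,Z_i)$.

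\subsection{Identification}

For scalar variables $U_i,V_i$, put $u=\E X_iU_i$ and $v=\E X_iV_i$, and define
\begin{equation}\label{S}
S(w)=\E U_iV_i-u^\top(\Sigma-w)^{-1}v,\qquad \theta(U,V)=S(0).
\end{equation}
Thus $\theta(U,V)$ is the partial covariance of $U_i$ and $V_i$ given $X_i$, and $S(w)$ is its ridge version with penalty $-w$. Let $C_Y,C_D\in\R^{p_z}$ have entries $\theta(Z_j,Y)$ and $\theta(Z_j,D)$, where $Z_j$ is the $j$th instrument. If $\Sigma_{Z\cdot X}$ is the partial covariance matrix of the instruments, then \eqref{model} gives
\[
C_D=\Sigma_{Z\cdot X}\gamma,\qquad C_Y=\beta C_D+\Sigma_{Z\cdot X}\pi .
\]
Under $\mathbb H_0$ we have $C_Y=\beta C_D$, which identifies $\beta$ when $C_D\ne0$. Both testing and estimation therefore reduce to estimating partial covariances.

\subsection{A Ridge-Based Estimator}\label{sec:constr}

Let $K=XX^\top/n$, an $n\times n$ matrix. For $\im z>0$, define
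\begin{equation}\label{Shat}
\hat S(z)=\frac{U^\top(K-z)^{-1}V}{\tr(K-z)^{-1}},\qquad \hat w(z)=-\frac{n}{\tr(K-z)^{-1}} .
\end{equation}
We show in the Appendix that $\hat S(z)$ estimates $S(\hat w(z))$ at nearly the root-$n$ rate. As $z$ varies, $\hat w(z)$ approximately covers the part of the upper half-plane outside the disc $|w-1|\le\sqrt\tau$. The target $w=0$ is inside this disc because $\tau>1$. We reach it by extrapolation, using the fact that $S$ is analytic off $[1/\kappa,1]$.

It is convenient to work with $x=1-w$. The disc becomes $|x|\le\sqrt\tau$, the singularities lie in $[0,\delta]$, and the target is $x=1$. For $\im x\ge0$, set
\[
\mathcal I(x)=\int_0^x\frac{dy}{\sqrt{y(\delta-y)(\tau-\delta y)}},\qquad
\chi(x)=-\exp\Big\{-\frac{\mathrm i\pi\,\mathcal I(x)}{\mathcal I(\delta)}\Big\},
\]
with the branch that is positive on $(0,\delta)$. (In such formulas $\pi$ is the usual constant.) Extend $\chi$ by $\chi(\bar x)=\overline{\chi(x)}$. Put
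\[
H=\log\chi(\sqrt\tau),\quad N=\Big\lceil\frac{\log n}{2H}\Big\rceil,\quad \eta=\frac1{\log n},\quad \varrho_1=(1+\eta)\sqrt\tau,\quad \varrho_2=(1+\eta)\varrho_1,
\]
and define the weight
\begin{equation}\label{Psi}
\Psi(x)=\frac{\chi(x)^N+\chi(x)^{-N}}2\,\exp\Big\{-4\,\frac{\varrho_2^2+x^2}{\varrho_2^2-x^2}\Big\}.
\end{equation}
The first factor plays the role of a Chebyshev polynomial. It is at most one in modulus on $[0,\delta]$, of order $n^{\omega/2}$ at $x=1$, and $O(n^{1/2})$ on the circle $|x|=\varrho_1$. The second factor suppresses the two points where this circle crosses the real axis.

Let $\mathcal Z_n$ be a $1/n$-net, with $O(n^2)$ points, of
\[
\mathcal Z=\{z\in\C:\im z\ge\eta^2,\ |z|\le6\tau\}.
\]
For $\vartheta\in[\eta,\pi-\eta]$, put $x_\vartheta=\varrho_1e^{-\mathrm i\vartheta}$, and let $\hat z_\vartheta$ minimize $|\hat w(z)-(1-x_\vartheta)|$ over $\mathcal Z_n$, with ties broken in a fixed order. Define the real symmetric matrix
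\begin{equation}\label{Ahat}
\hat A=\frac1{\pi\Psi(1)}\,\re\int_\eta^{\pi-\eta}\frac{x_\vartheta\Psi(x_\vartheta)}{x_\vartheta-1}\cdot\frac{(K-\hat z_\vartheta)^{-1}}{\tr(K-\hat z_\vartheta)^{-1}}\,d\vartheta .
\end{equation}
It depends only on $X$ and $\kappa$, and it takes the place of the normalized least squares residual matrix. Our estimators are
\begin{equation}\label{est}
\hat\theta(U,V)=U^\top\hat AV,\qquad \hat C_Y=Z^\top\hat AY,\qquad \hat C_D=Z^\top\hat AD,\qquad \hat\beta=\hat C_{Y,\hat\jmath}\big/\hat C_{D,\hat\jmath},
\end{equation}
where $\hat\jmath$ maximizes $|\hat C_{D,j}|$.

\subsection{Asymptotic Properties of the Estimator}

Fix constants $1<\tau_1\le\tau_2<\infty$, $\kappa>1$ and $B\ge2$.

\begin{assumption}\label{as:dim}
$\tau=p_x/n\in[\tau_1,\tau_2]$ and $1\le p_z\le n^B$.
\end{assumption}

\begin{assumption}\label{as:X}
(i) The eigenvalues of $\Sigma$ lie in $[1/\kappa,1]$. (ii) $\|a^\top X_i\|_{\psi_2}\le B\|a\|$ for all $a\in\R^{p_x}$. (iii) $\operatorname{Var}(X_i^\top AX_i)\le Bp_x\|A\|^2$ for all real symmetric $A$.
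\end{assumption}

\begin{assumption}\label{as:YDZ}
$Y_i$, $D_i$ and each entry of $Z_i$ have sub-Gaussian norm at most $B$.
\end{assumption}

Parts (i) and (ii) of Assumption~\ref{as:X} correspond to Assumption~1 of Fan, Guo and Mei (2022), with the upper eigenvalue bound scaled to one. Part (iii) is additional, and is the usual condition for a Marchenko--Pastur law. It holds for Gaussian covariates and, with a suitable $B$, for $X_i=\Sigma^{1/2}X_i^0$ when $X_i^0$ has independent standardized sub-Gaussian entries. The correlation among the instruments is unrestricted.

Let $\mathcal P$ be the class of laws that satisfy \eqref{model} and Assumptions~\ref{as:X}--\ref{as:YDZ}. Let $\mathcal P_0$ be the subclass for which \eqref{model} holds with $\pi=0$.

\begin{theorem}[upper bound]\label{thm:upper}
Suppose that Assumptions~\ref{as:dim}--\ref{as:X} hold. There is an absolute constant $C_0$ with the following property. Put
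\[
r_n=(\log n)^{C_0}\,n^{-\omega/2}.
\]
For large $n$, if $(U_i,V_i,X_i)$ are i.i.d.\ with $\|U_i\|_{\psi_2},\|V_i\|_{\psi_2}\le B$, then
\[
\Pr\big(|\hat\theta(U,V)-\theta(U,V)|>r_n\big)\le n^{-B-2}.
\]
\end{theorem}

\begin{corollary}\label{cor}
Under Assumption~\ref{as:dim}, for large $n$ and every $P\in\mathcal P$, with probability at least $1-1/n$,
\begin{equation}\label{unif}
\|\hat C_Y-C_Y\|_\infty\le r_n,\qquad\|\hat C_D-C_D\|_\infty\le r_n .
\end{equation}
If also $P\in\mathcal P_0$ and $\|C_D\|_\infty\ge2r_n$, then on this event
$|\hat\beta-\beta|\le2(1+|\beta|)\,r_n/\|C_D\|_\infty$.
\end{corollary}

The next theorem shows that the exponent cannot be improved.

\begin{theorem}[lower bound]\label{thm:lower}
Under Assumption~\ref{as:dim}, there is $c>0$ such that, for large $n$,
\[
\inf_{\tilde\beta}\ \sup_{P\in\mathcal P_0:\ \|C_D\|_\infty\ge1}P\big(|\tilde\beta-\beta|\ge c\,n^{-\omega/2}\big)\ge\frac13 ,
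\]
where the infimum is over all estimators. This remains true if the supremum is restricted to Gaussian laws with $D=Z_1$. The same bound holds over $\mathcal P$ for estimating the residual variance $\theta(Y,Y)$.
\end{theorem}

\begin{remark}[Linear regression]
When $D=Z_1$ and $\pi=0$, the parameter $\beta$ is the coefficient of $D$ in the regression of $Y$ on $D$ and $X$. The two theorems therefore give the minimax rate, up to logarithms, for one coefficient of a dense linear model with unknown design covariance.
\end{remark}

\begin{remark}[Approximately known covariance]
Partial covariances are unchanged by an invertible linear transformation of $X_i$. If $\Sigma_0/\kappa\preceq\Sigma\preceq\Sigma_0$ for a known matrix $\Sigma_0$, the results apply to $\Sigma_0^{-1/2}X_i$. So $\kappa$ measures how well $\Sigma$ is known, and any fixed relative uncertainty destroys the root-$n$ rate.
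\end{remark}

\section{Overidentifying Restriction Test}\label{sec:test}

Now let $p_z\ge2$. A violation $\pi$ proportional to $\gamma$ is indistinguishable from a change in $\beta$. We therefore measure the violation by
\[
\Delta(P)=\inf_{b\in\R}\frac{\|C_Y-bC_D\|_\infty}{1+|b|},
\]
and define the alternative set $\mathcal P_1(\rho)=\{P\in\mathcal P:\Delta(P)\ge\rho\}$. Under $\mathbb H_0$, $\Delta=0$. Suppose, for comparison, that $p_z$, $|\beta|$ and $\|\pi\|$ are bounded, that $\Sigma_{Z\cdot X}$ has eigenvalues bounded away from zero, and that the instruments are strong. Then $\Delta$ has the order of the distance from $\pi$ to the line spanned by $\gamma$, which is the signal used by Fan, Guo and Mei (2022).

\subsection{The M Test}

Our maximum statistic is the sample analog of $\Delta$,
\begin{equation}\label{Mn}
M_n=\inf_{b\in\R}\frac{\|\hat C_Y-b\hat C_D\|_\infty}{1+|b|}.
\end{equation}
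It minimizes over $b$ and does not plug in an estimate of $\beta$, so instrument strength plays no role in its validity.

\begin{theorem}[size and power of the M test]\label{thm:test}
Under Assumption~\ref{as:dim}, for large $n$,
\[
\sup_{P\in\mathcal P_0}P(M_n>r_n)\le\frac1n,\qquad \inf_{P\in\mathcal P_1(3r_n)}P(M_n>r_n)\ge1-\frac1n .
\]
\end{theorem}

\noindent\textbf{Algorithm 1 (M test without sparsity).}
\begin{enumerate}
\item Compute the eigendecomposition of $K$, and evaluate $\hat w$ on $\mathcal Z_n$.
\item Form $\hat A$ from \eqref{Psi} and \eqref{Ahat}.
\item Compute $\hat C_Y$ and $\hat C_D$ from \eqref{est}, and $M_n$ from \eqref{Mn}.
\item Reject $\mathbb H_0$ if $M_n>r_n$.
\end{enumerate}

\subsection{The Limit of Power Enhancement}

No other test can improve this detection boundary by more than a logarithmic factor.

\begin{theorem}[optimality]\label{thm:testlower}
Suppose that Assumption~\ref{as:dim} holds, $p_z\ge2$, and $0<\rho_n=o(n^{-\omega/2})$. Then every sequence of tests $\phi_n$ satisfies
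\[
\limsup_{n\to\infty}\Big\{\inf_{P\in\mathcal P_1(\rho_n)}\E_P\phi_n-\sup_{P\in\mathcal P_0}\E_P\phi_n\Big\}\le0 .
\]
This remains true if both classes are restricted to Gaussian laws with $\|C_D\|_\infty\ge1$.
\end{theorem}

\begin{remark}[The least favorable model]
In the proof, $\Sigma$ equals the identity except on a hidden subspace of dimension $O(\log n)$, where its eigenvalues are smaller. The covariate coefficients lie in that subspace and have bounded Euclidean norm. Heteroskedasticity, non-normality and weak instruments thus have no effect on the minimax exponent.
\end{remark}

\section{Numerical Illustration}\label{sec:num}

Table~\ref{tab} reports the exponent of the optimal rate. The parametric value is $0.5$.

\begin{table}[h]
\centering
\caption{The exponent $\omega/2$, from \eqref{omega}.}\label{tab}
\begin{tabular}{c|cccc}
\hline\hline
 & $\tau=1.25$ & $\tau=2$ & $\tau=5$ & $\tau=20$\\ \hline
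$\kappa=2$ & 0.46 & 0.39 & 0.31 & 0.25\\
$\kappa=10$ & 0.33 & 0.22 & 0.15 & 0.11\\
\hline\hline
\end{tabular}
\end{table}

Formula \eqref{omega} shows that $\omega\to1$ as $\tau\downarrow1$ or $\kappa\downarrow1$, and that $\omega\to0$ as $\tau\to\infty$ or $\kappa\to\infty$. Appending independent standard normal covariates changes no partial covariance, and this gives two further conclusions. If $p_x\le n$, including the case $p_x=n$, the rate $n^{-1/2+\epsilon}$ is attainable for every $\epsilon>0$. If $p_x/n\to\infty$, no polynomial rate is attainable uniformly.

\section{Conclusion}\label{sec:conc}

Instrument validity can be tested with more covariates than observations and no sparsity. The optimal rate is a power of $n$ determined by the aspect ratio and the eigenvalue bounds, and the same power governs estimation of the treatment effect.

The results concern rates. The upper and lower bounds differ by a power of $\log n$, the critical value is conservative, and the procedure takes the eigenvalue bounds as given. We do not derive a limiting distribution or study finite-sample tuning. Both would be needed for a test with exact asymptotic size that is ready for routine use.

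\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Bai, Z. and Zhou, W. (2008). Large sample covariance matrices without independence structures in columns. \emph{Statistica Sinica} 18, 425--442.

Belloni, A., Chernozhukov, V. and Hansen, C. (2014). Inference on treatment effects after selection among high-dimensional controls. \emph{Review of Economic Studies} 81, 608--650.

Bradic, J., Fan, J. and Zhu, Y. (2022). Testability of high-dimensional linear models with nonsparse structures. \emph{Annals of Statistics} 50, 615--639.

Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. \emph{Annals of Statistics} 45, 615--646.

Cattaneo, M. D., Jansson, M. and Newey, W. K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. \emph{Journal of the American Statistical Association} 113, 1350--1361.

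Chao, J. C., Hausman, J. A., Newey, W. K., Swanson, N. R. and Woutersen, T. (2014). Testing overidentifying restrictions with many instruments and heteroskedasticity. \emph{Journal of Econometrics} 178, 15--21.

Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, Vol.~I, 317--366.

Dicker, L. H. (2014). Variance estimation in high-dimensional linear models. \emph{Biometrika} 101, 269--284.

Fan, Q., Guo, Z. and Mei, Z. (2022). A heteroskedasticity-robust overidentifying restriction test with high-dimensional covariates. arXiv:2205.00171.

Hansen, L. P. (1982). Large sample properties of generalized method of moments estimators. \emph{Econometrica} 50, 1029--1054.

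Hastie, T., Montanari, A., Rosset, S. and Tibshirani, R. J. (2022). Surprises in high-dimensional ridgeless least squares interpolation. \emph{Annals of Statistics} 50, 949--986.

Javanmard, A. and Montanari, A. (2014). Confidence intervals and hypothesis testing for high-dimensional regression. \emph{Journal of Machine Learning Research} 15, 2869--2909.

Koles\'ar, M. (2018). Minimum distance approach to inference with many instruments. \emph{Journal of Econometrics} 204, 86--100.

Koles\'ar, M., M\"uller, U. K. and Roelsgaard, S. T. (2023). The fragility of sparsity. arXiv:2311.02299.

Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. \emph{Advances in Neural Information Processing Systems} 31.

Lim, D., Min, P., Tan, J. H. W. and Wei, J. (2026). Honest inference for high-dimensional linear models. arXiv:2610.16503.

Meng, A. (2026). Weak-instrument inference and model diagnostics in double machine learning for linear instrumental variable models. arXiv:2611.10863.

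Mestre, X. (2008). Improved estimation of eigenvalues and eigenvectors of covariance matrices using their sample estimates. \emph{IEEE Transactions on Information Theory} 54, 5113--5129.

Polyanskiy, Y., Suresh, A. T. and Wu, Y. (2017). Sample complexity of population recovery. \emph{Conference on Learning Theory}.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In \emph{Probability and Statistics: Essays in Honor of David A. Freedman}, 335--421.

Sargan, J. D. (1958). The estimation of economic relationships using instrumental variables. \emph{Econometrica} 26, 393--415.

Silverstein, J. W. and Bai, Z. D. (1995). On the empirical distribution of eigenvalues of a class of large dimensional random matrices. \emph{Journal of Multivariate Analysis} 54, 175--192.

Sunada, K., Matsushita, Y. and Otsu, T. (2026). Power enhancement via cross-fit variance estimation: applications to specification, overidentification, and many-restriction testing. arXiv:2610.06119.

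Trefethen, L. N. (2020). Quantifying the ill-conditioning of analytic continuation. \emph{BIT Numerical Mathematics} 60, 901--915.

Verzelen, N. and Gassiat, E. (2018). Adaptive estimation of high-dimensional signal-to-noise ratios. \emph{Bernoulli} 24, 3683--3710.
\par}

\appendix
\section{Proofs}

Throughout, $n$ is large and $p=p_x$. The symbol $\ell$ denotes a quantity of the form $C(\log n)^a$ with an absolute exponent $a$, and it may change between occurrences. For vectors and matrices, $O(\cdot)$ refers to $\|\cdot\|$.

We use two standard inequalities. First, let $F$ be a function of independent observations, and let $F^{(i)}$ not depend on observation $i$. Burkholder's inequality gives, for $r\ge2$,
\begin{equation}\label{burk}
\|F-\E F\|_{L^r}\le Cr\Big(\sum_i\|F-F^{(i)}\|_{L^r}^2\Big)^{1/2}.
\end{equation}
Second, for $m\ge n$, the $n$ singular values of an $n\times m$ standard Gaussian matrix lie in
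\begin{equation}\label{DS}
[\sqrt m-\sqrt n-t,\ \sqrt m+\sqrt n+t]
\end{equation}
with probability at least $1-2e^{-t^2/2}$ (Davidson and Szarek, 2001, Theorem II.13).

\subsection{Preliminary Lemmas}

The constants in the next two lemmas are uniform for $(\tau,\delta)$ in compact subsets of $(1,\infty)\times(0,1)$. On such sets $\omega$ is bounded away from $0$ and $1$. It is also a smooth function of $(\tau,\delta)$, as the substitution $x=\delta+y^2$ in \eqref{omega} shows.

\begin{lemma}\label{lem:conf}
The function $\chi$ is holomorphic and nonzero on $\mathcal A=\C\setminus([0,\delta]\cup[\tau/\delta,\infty))$. It has continuous boundary values of modulus one on each side of $[0,\delta]$. The function $h=\log|\chi|\ge0$ satisfies the following.
\begin{enumerate}
\item[(a)] $h=H$ on $|x|=\sqrt\tau$, and $h\ge H$ outside this circle. Also $c\le H\le C$ and $\chi(1)=e^{\omega H}$.
\item[(b)] $|h(x)-H|\le C\big||x|-\sqrt\tau\big|$ whenever $\big||x|-\sqrt\tau\big|\le c$.
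\item[(c)] $(\chi^N+\chi^{-N})/2$ extends holomorphically to $\C\setminus[\tau/\delta,\infty)$. Its modulus is at most $e^{Nh}$, and at most one on $[0,\delta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Schwarz--Christoffel formula, $\mathcal I$ maps the upper half-plane conformally onto a rectangle and is continuous up to the boundary. The vertices $0$, $a_1$, $a_1+\mathrm ia_2$, $\mathrm ia_2$ are the images of $0$, $\delta$, $\tau/\delta$, $\infty$, where $a_1=\mathcal I(\delta)$ and $a_2>0$. Hence $\chi$ is real on $(-\infty,0)$ and positive on $(\delta,\tau/\delta)$, and Schwarz reflection extends it to $\mathcal A$.

In the upper half-plane $h=\pi\im\mathcal I/a_1$. So $h$ is bounded and harmonic on $\mathcal A$, equals $0$ on $[0,\delta]$, and equals $\pi a_2/a_1$ on $[\tau/\delta,\infty]$. The inversion $x\mapsto\tau/\bar x$ exchanges these two slits. By the maximum principle, $h(x)+h(\tau/\bar x)=\pi a_2/a_1$. Thus $h$ is constant on $|x|=\sqrt\tau$, with value $H=\pi a_2/(2a_1)$, and $h\ge H$ outside the circle. For $x\in(\delta,\tau/\delta)$,
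\[
h(x)=\frac{\pi}{a_1}\int_\delta^x\frac{dy}{\sqrt{y(y-\delta)(\tau-\delta y)}} .
\]
This gives $h(1)/H=\omega$ and shows that $H$ is positive and continuous in $(\tau,\delta)$. Part (a) follows. It also gives the description of $\omega$ by Brownian motion.

Part (b) is the interior gradient bound for a bounded harmonic function. For (c), the two boundary values of $\chi$ at a point of $[0,\delta]$ are conjugate and of modulus one, hence reciprocal. So $\chi^N+\chi^{-N}$ is continuous across $[0,\delta]$, and it is holomorphic there by Morera's theorem. The bounds are immediate.
\end{proof}

By the choice of $N$,
\begin{equation}\label{NH}
n^{1/2}\le e^{NH}\le Cn^{1/2}.
\end{equation}
The next lemma supplies the perturbation used in the lower bounds.

\begin{lemma}\label{lem:dual}
There are $J\le C\log n$ points $s_j\in(0,\delta)$ and real weights $\mu_j$, with $\sum_j|\mu_j|\le1$, such that $F(x)=\sum_j\mu_jx/(x-s_j)$ satisfies
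\[
F(1)\ge c\,n^{-\omega/2},\qquad |F(x)|\le Cn^{-1/2}\quad\text{for }|x|\ge\sqrt\tau-n^{-1/7},\text{ including }x=\infty .
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the signed measure on $(0,\delta)$ with density $-\pi^{-1}\im\{\chi(s+\mathrm i0)^{-N}\}$. Its total variation is at most one. Apply Cauchy's formula to $\chi^{-N}$ in the region between $[0,\delta]$ and the circle of radius $(\sqrt\tau+\tau/\delta)/2$. On this circle $|\chi|^{-N}\le n^{-1/2}$, by Lemma~\ref{lem:conf}(a) and \eqref{NH}. Hence
\[
\chi(x)^{-N}=\int\frac{\mu(ds)}{x-s}+O(n^{-1/2}),\qquad 1\le|x|\le\sqrt\tau .
\]
Put $F_0(x)=\int x(x-s)^{-1}\mu(ds)$. Then $F_0(1)=e^{-N\omega H}+O(n^{-1/2})\ge cn^{-\omega/2}$. On the circle $|x|=\sqrt\tau-n^{-1/7}$, Lemma~\ref{lem:conf}(b) gives $|F_0|\le Cn^{-1/2}$. Since $F_0$ is holomorphic outside this circle and at infinity, the bound extends to the exterior.

By Carath\'eodory's theorem, the positive and negative parts of $\mu$ can each be replaced by a measure with at most $m$ atoms in $(0,\delta)$ and the same moments of orders $0,\dots,m-1$. Let $F$ correspond to the resulting measure. Since $x/(x-s)=\sum_{k\ge0}(s/x)^k$, we have $|F-F_0|\le2\delta^m/(1-\delta)$ on $|x|\ge1$. This is at most $1/n$ for a suitable $m\le C\log n$.
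\end{proof}

\subsection{Proofs for Section~\ref{sec:est}}

\subsubsection{Essential Propositions}

For $\im w>0$, define
\[
\zeta(w)=w\Big\{1-\frac1n\tr\Sigma(\Sigma-w)^{-1}\Big\}.
\]
Note that $\|u\|,\|v\|\le C$ in \eqref{S}, because $\Sigma\preceq I$.

\begin{proposition}\label{prop:ridge}
Under the conditions of Theorem~\ref{thm:upper}, for each $z\in\mathcal Z$ there is a nonrandom $w(z)$ with $\im w(z)\ge\eta^2$ and $|\zeta(w(z))-z|\le\ell n^{-1/2}$ such that, with probability at least $1-Cn^{-B-5}$,
\[
|\hat w(z)-w(z)|+|\hat S(z)-S(w(z))|\le\ell n^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $\hat\Sigma=X^\top X/n$ and
\[
G=(\hat\Sigma-z)^{-1},\qquad b_V=GX^\top V/n,\qquad T=U^\top(V-Xb_V)/n .
\]
A superscript $(i)$ means that observation $i$ is deleted from all sums, with the divisor $n$ kept. Put
\[
\xi_i=\big(1+X_i^\top G^{(i)}X_i/n\big)^{-1},\qquad \bar q=n^{-1}\E\tr\Sigma G^{(1)},\qquad \xi=(1+\bar q)^{-1},\qquad w=w(z)=z/\xi .
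\]

\emph{Step 1: basic bounds.} For $k\ge0$ we have $\im\{z/(k-z)\}\ge0$. So both $z/\xi_i$ and $w$ have imaginary part at least $\im z$. It follows that $\|G\|$, $\|G^{(i)}\|$, $|\xi_i|$, $|\xi|^{\pm1}$, $|w|$ and $\|(\Sigma-w)^{-1}\|$ are all at most $\ell$. The Sherman--Morrison formula gives
\[
GX_i=\xi_iG^{(i)}X_i,\qquad G-G^{(i)}=-\xi_iG^{(i)}X_iX_i^\top G^{(i)}/n .
\]
Since $|\xi_i|^{-1}\ge\im z\,\|G^{(i)}X_i\|^2/n$, we get $|\tr A(G-G^{(i)})|\le\|A\|/\im z$ for every $A$. By \eqref{burk}, $n^{-1}\tr G$ and $n^{-1}\tr\Sigma G^{(1)}$ are within $\ell rn^{-1/2}$ of their means in $L^r$.

Apply Assumption~\ref{as:X}(iii) to the real and imaginary parts of $G^{(1)}$, which is independent of $X_1$. This yields $\|X_1^\top G^{(1)}X_1/n-\bar q\|_{L^2}\le\ell n^{-1/2}$, and therefore
\begin{equation}\label{xi}
\|\xi_1-\xi\|_{L^2}\le\ell n^{-1/2}.
\end{equation}

\emph{Step 2: the equation for $w$.} We have $I+zG=G\hat\Sigma=n^{-1}\sum_i\xi_iG^{(i)}X_iX_i^\top$. Take expectations and test against unit vectors on both sides. By \eqref{xi}, H\"older's inequality and Assumption~\ref{as:X}(ii), replacing $\xi_i$ by $\xi$ costs $O(\ell n^{-1/2})$. In the same way, $\E G-\E G^{(1)}=O(\ell/n)$. As $z=\xi w$, we obtain
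\[
\xi\,\E G^{(1)}(\Sigma-w)=I+O(\ell n^{-1/2}).
\]
Multiply by $(\Sigma-w)^{-1}\Sigma/n$ and take the trace. The left side becomes $\xi\bar q=1-z/w$. Hence $\zeta(w)=z+O(\ell n^{-1/2})$.

\emph{Step 3: the statistic $T$.} Let $R_{V,i}=V_i-X_i^\top b_V^{(i)}$, and define $R_{U,i}$ similarly. Subtracting the normal equations for $b_V^{(i)}$ from those for $b_V$ gives
\begin{equation}\label{loo}
V_i-X_i^\top b_V=\xi_iR_{V,i},\qquad b_V-b_V^{(i)}=\frac{\xi_iR_{V,i}G^{(i)}X_i}{n},\qquad T-T^{(i)}=\frac{\xi_iR_{U,i}R_{V,i}}n .
\end{equation}
Since $\sup_{k\ge0}\sqrt k/|k-z|\le\ell$, we have $\|b_V^{(i)}\|\le\ell\,(n^{-1}\sum_{j\ne i}V_j^2)^{1/2}$. This vector is independent of observation $i$, so $\|R_{V,i}\|_{L^r}\le\ell r$, and likewise for $U$. Then \eqref{burk} gives
\begin{equation}\label{Tconc}
\|T-\E T\|_{L^r}\le\ell r^3n^{-1/2}.
\end{equation}

Let $\bar b=\E b_V^{(1)}$. By \eqref{loo}, $\E b_V=\bar b+O(\ell/n)$. The normal equations read $-zb_V=n^{-1}\sum_iX_i\xi_iR_{V,i}$. Taking expectations, testing against unit vectors and using \eqref{xi}, we get
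\[
-z\bar b=\xi(v-\Sigma\bar b)+O(\ell n^{-1/2}),
\]
so that $\bar b=(\Sigma-w)^{-1}v+O(\ell n^{-1/2})$. Consequently,
\begin{equation}\label{Tmean}
\E T=\E[U_1\xi_1R_{V,1}]=\xi(\E U_1V_1-u^\top\bar b)+O(\ell n^{-1/2})=\xi S(w)+O(\ell n^{-1/2}).
\end{equation}

\emph{Step 4: conclusion.} The matrix $I-XGX^\top/n=-z(K-z)^{-1}$ has diagonal entries $\xi_i$. Put $\hat\xi=n^{-1}\sum_i\xi_i$. Then
\[
\hat w(z)=z/\hat\xi,\qquad \hat S(z)=T/\hat\xi,\qquad \hat\xi=1-\tau-zn^{-1}\tr G .
\]
Step 1 gives $\|\hat\xi-\xi\|_{L^r}\le\ell rn^{-1/2}$. Apply Markov's inequality with $r=(B+5)\log n$ to this bound and to \eqref{Tconc}, and use \eqref{Tmean}. With probability at least $1-Cn^{-B-5}$,
\[
|\hat\xi-\xi|+|T-\xi S(w)|\le\ell n^{-1/2}.
\]
Since $|\xi|^{-1}$ and $|S(w)|$ are at most $\ell$, the claim follows.
\end{proof}

The next proposition shows that the same circle can be used for every admissible spectrum of $\Sigma$.

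\begin{proposition}\label{prop:circle}
Under the conditions of Theorem~\ref{thm:upper}, with probability at least $1-n^{-B-2}$,
\[
\sup_{\eta\le\vartheta\le\pi-\eta}\big|\hat S(\hat z_\vartheta)-S(1-x_\vartheta)\big|\le\ell n^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $t_1,\dots,t_p$ be the eigenvalues of $\Sigma$, and let $\Lambda(w)=n^{-1}\sum_jt_j^2/|t_j-w|^2$. Direct calculation gives
\begin{align}
\im\zeta(w)&=\{1-\Lambda(w)\}\im w,\label{imz}\\
\zeta(w)-\zeta(w_0)&=(w-w_0)\Big\{1-\frac1n\sum_j\frac{t_j^2}{(t_j-w)(t_j-w_0)}\Big\}.\label{diffz}
\end{align}
Fix $\vartheta$ and put $w_0=1-x_\vartheta$. Then $\im w_0\ge\varrho_1\sin\eta\ge\eta$. Because $\varrho_1>1$, every $t\in(0,1]$ satisfies
\[
|t-w_0|=|x_\vartheta-(1-t)|\ge\varrho_1-(1-t)\ge t\varrho_1 .
\]
Hence $\Lambda(w_0)\le\tau/\varrho_1^2\le1-\eta$. It follows that $\im\zeta(w_0)\ge\eta^2$ and $|\zeta(w_0)|\le(1+\varrho_1)(1+\tau/\varrho_1)\le6\tau$. So $\zeta(w_0)\in\mathcal Z$.

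Choose $z\in\mathcal Z_n$ within $1/n$ of $\zeta(w_0)$, and let $w=w(z)$. By Proposition~\ref{prop:ridge}, $|\zeta(w)-\zeta(w_0)|\le\ell n^{-1/2}$. In particular $\im\zeta(w)>0$, so $\Lambda(w)<1$ by \eqref{imz}. By the Cauchy--Schwarz inequality, the braces in \eqref{diffz} have modulus at least $1-\sqrt{1-\eta}\ge\eta/2$. Thus $|w(z)-w_0|\le\ell n^{-1/2}$.

By a union bound, the conclusion of Proposition~\ref{prop:ridge} holds on all of $\mathcal Z_n$ with probability at least $1-n^{-B-2}$. On this event,
\[
|\hat w(\hat z_\vartheta)-w_0|\le|\hat w(z)-w_0|\le\ell n^{-1/2},
\]
and so $|w(\hat z_\vartheta)-w_0|\le\ell n^{-1/2}$. Finally, $S$ is $\ell$-Lipschitz on the half-plane $\im w\ge\eta^2$. All these bounds are uniform in $\vartheta$.
\end{proof}

The last proposition contains the least favorable construction. Consider centered Gaussian laws of $(X_i,y_i)$ of the form
\begin{equation}\label{gauss}
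y_i=X_i^\top b+\sigma\varepsilon_i,\qquad X_i\sim N(0,\Sigma),\qquad \kappa^{-1}I\preceq\Sigma\preceq I,\qquad b^\top\Sigma b\le\tfrac12,
\end{equation}
where $\varepsilon_i\sim N(0,1)$ is independent of $X_i$.

\begin{proposition}\label{prop:prior}
There is $c_1>0$ such that the following holds for $0<\alpha\le c_1$ and large $n$. There are numbers $\sigma_0=1$ and $\sigma_1$, with
\[
c\,\alpha\,n^{-\omega/2}\le\sigma_1^2-1\le\tfrac12,
\]
and priors $\Pi_0,\Pi_1$ on the laws \eqref{gauss} with $\sigma=\sigma_0,\sigma_1$ respectively, such that the two mixture laws of the sample $(X,y)$ are at total variation distance at most $C\alpha+o(1)$. The $o(1)$ term does not depend on $\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1: a rational function that is small on the sample spectrum.} Apply Lemma~\ref{lem:dual} with $\delta'=\delta-n^{-1/3}$ in place of $\delta$. Since $\omega$ is smooth, this changes $n^{-\omega/2}$ only by a factor $1+o(1)$. With the resulting $s_j$, $\mu_j$ and $F$, put
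\[
\lambda_j=\frac{(1-s_j)(\tau-s_j)}{s_j},\qquad d_j=\frac{\alpha\mu_j(\tau-s_j^2)}{(1-s_j)(\tau-s_j)},\qquad g(k)=\sum_{j=1}^J\frac{d_j\lambda_j}{k+\lambda_j}.
\]
For $c_1$ small, $\sum_j|d_j|\le1/2$. Given $k\ge0$, let $x,x'$ be the roots of $x^2-(1+\tau-k)x+\tau=0$. Then
\[
(x-s)(x'-s)=(1-s)(\tau-s)+sk,\qquad \frac x{x-s}+\frac{x'}{x'-s}-1=\frac{\tau-s^2}{(x-s)(x'-s)} .
\]
These identities give
\[
g(k)=\alpha\{F(x)+F(x')-F(\infty)\}.
\]
At $k=0$ the roots are $1$ and $\tau$. For $k$ in the interval $\mathcal K=[(\sqrt\tau-1)^2,(\sqrt\tau+1)^2]$, both roots have modulus $\sqrt\tau$. For $k$ within $Cn^{-1/3}$ of $\mathcal K$, both have modulus at least $\sqrt\tau-O(n^{-1/6})$. Lemma~\ref{lem:dual} therefore yields
\begin{equation}\label{g}
g(0)=\sum_jd_j\ge c\alpha n^{-\omega/2},\qquad |g(k)|\le C\alpha n^{-1/2}\quad\text{if }\operatorname{dist}(k,\mathcal K)\le Cn^{-1/3}.
\end{equation}

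\emph{Step 2: a conjugate prior.} Draw $Q=(q_1,\dots,q_J)\in\R^{p\times J}$ from the density proportional to
\[
\det(I+QQ^\top)^{-n/2}\exp\Big(-\frac n2\sum_j\lambda_j\|q_j\|^2\Big).
\]
Given $Q$, let the $X_i$ be independent $N(0,\Sigma_Q)$ with $\Sigma_Q=(I+QQ^\top)^{-1}$. The determinant in the prior cancels the one in the likelihood. With $\hat\Sigma=X^\top X/n$, the joint density of $(Q,X)$ is thus proportional to
\[
\exp\Big(-\frac12\tr X^\top X-\frac n2\sum_jq_j^\top(\lambda_j+\hat\Sigma)q_j\Big).
\]
Hence, given $X$, the columns of $Q$ are independent, with
\begin{equation}\label{post}
q_j\mid X\sim N\big(0,\ n^{-1}(\lambda_j+\hat\Sigma)^{-1}\big).
\end{equation}

Let $d_j^\pm=\max(\pm d_j,0)$, and define the two hypotheses by
\[
b_0=\sum_j\sqrt{d_j^+}\,q_j,\quad\sigma_0^2=1;\qquad\qquad b_1=\sum_j\sqrt{d_j^-}\,q_j,\quad\sigma_1^2=1+g(0).
\]
Since $Q^\top\Sigma_QQ\preceq I$, we have $b_m^\top\Sigma_Qb_m\le\sum_j|d_j|\le1/2$ for $m=0,1$. The law of $X$ is the same under both hypotheses. By \eqref{post} and the identity $n^{-1}X(\lambda+\hat\Sigma)^{-1}X^\top=K(\lambda+K)^{-1}$, the law of $y$ given $X$ under hypothesis $m$ is exactly $N(0,g_m(K))$, where
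\[
g_0(k)=1+\sum_j\frac{d_j^+k}{k+\lambda_j},\qquad g_1(k)=1+g(0)+\sum_j\frac{d_j^-k}{k+\lambda_j}.
\]
Note that $g_1-g_0=g$ and $g_0\ge1$.

\emph{Step 3: the distance between the mixtures.} Write $X=X_0\Sigma_Q^{1/2}$, where $X_0$ is a standard Gaussian matrix independent of $Q$. Let $P_Q$ be the projection onto the orthogonal complement of the columns of $Q$. It has rank at least $p-J$, and $P_Q\preceq\Sigma_Q\preceq I$. So
\[
X_0P_QX_0^\top/n\preceq K\preceq X_0X_0^\top/n .
\]
By \eqref{DS} with $t=n^{1/6}$, with probability $1-o(1)$ all eigenvalues $k_1,\dots,k_n$ of $K$ are within $Cn^{-1/3}$ of $\mathcal K$. On this event, \eqref{g} bounds the Kullback--Leibler divergence between the two conditional laws of $y$ by
\[
\frac12\sum_{i=1}^n\Big\{\frac{g_1(k_i)}{g_0(k_i)}-1-\log\frac{g_1(k_i)}{g_0(k_i)}\Big\}\le\sum_{i=1}^ng(k_i)^2\le C\alpha^2 .
\]
By Pinsker's inequality, the total variation distance between the laws of $(X,y)$ is at most $C\alpha+o(1)$.

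\emph{Step 4: the eigenvalue constraint.} It remains to show that $\|Q\|^2\le\kappa-1$ with probability $1-o(1)$, since this is equivalent to $\Sigma_Q\succeq\kappa^{-1}I$. Put $\lambda'=(1-\delta')(\tau-\delta')/\delta'$. Then $\lambda_j\ge\lambda'\ge c$ for all $j$. By \eqref{post}, the conditional mean of $Q^\top Q$ given $X$ is diagonal, with entries at most $n^{-1}\tr(\lambda'+\hat\Sigma)^{-1}$. Each entry of $Q^\top Q$ has conditional variance at most $C/n$.

Let $\hat\Sigma_0=X_0^\top X_0/n$ and $a=n^{-1}\tr(\lambda'+\hat\Sigma_0)^{-1}$. The matrix $\hat\Sigma-\hat\Sigma_0$ has rank at most $2J$, so eigenvalue interlacing gives
\[
\|Q\|^2\le a+\frac{2J}{n\lambda'}+O_P\Big(\frac J{\sqrt n}\Big).
\]
To evaluate $a$, let $f_i=X_{0,i}^\top(\lambda'+\hat\Sigma_0^{(i)})^{-1}X_{0,i}/n$, with observation $i$ deleted as before. The Sherman--Morrison formula gives
\[
\tau-\lambda'a=\frac1n\sum_i\frac{f_i}{1+f_i}.
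\]
Given the other rows, $f_i$ has variance at most $C/n$, and its mean differs from $a$ by at most $C/n$. Therefore
\[
\lambda'a+\frac a{1+a}=\tau+O_P(n^{-1/2}).
\]
The left side increases in $a$ with slope at least $\lambda'$, and it equals $\tau$ at $a=\delta'/(1-\delta')$. Since $\delta'/(1-\delta')\le\kappa-1-n^{-1/3}$, we conclude that
\[
\|Q\|^2\le\kappa-1-n^{-1/3}+O_P(n^{-1/2}\log n).
\]
Define $\Pi_0$ and $\Pi_1$ by conditioning $Q$ on $\|Q\|^2\le\kappa-1$. This changes each mixture by $o(1)$ in total variation. The law of $(Q,X)$ does not involve $\alpha$, so neither do the $o(1)$ terms.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:upper} and Corollary~\ref{cor}}

By the spectral theorem applied to $I-\Sigma$,
\[
S(1-x)=\E U_iV_i-\int_{[0,\delta]}\frac{\nu(ds)}{x-s},
\]
where the signed measure $\nu$ has total variation at most $\|u\|\|v\|\le C$. By Lemma~\ref{lem:conf}(c), $\Psi$ is holomorphic in a neighborhood of $|x|\le\varrho_1$. The residue theorem and conjugate symmetry give
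\begin{equation}\label{res}
\frac1\pi\re\int_0^\pi\frac{x_\vartheta\Psi(x_\vartheta)}{x_\vartheta-1}\,S(1-x_\vartheta)\,d\vartheta=\Psi(1)\,\theta(U,V)+\int\frac{\Psi(s)}{1-s}\,\nu(ds),
\end{equation}
where now $x_\vartheta=\varrho_1e^{-\mathrm i\vartheta}$ for all $\vartheta\in[0,\pi]$.

We next bound $\Psi$. With $y=x^2/\varrho_2^2$, the second factor in \eqref{Psi} has modulus
\[
\exp\Big\{-4\,\frac{1-|y|^2}{|1-y|^2}\Big\}.
\]
This is at most one on $|x|\le\varrho_1$ and at least $c$ at $x=1$. If $x=x_\vartheta$ with $\vartheta$ within $\eta$ of $0$ or $\pi$, then $1-|y|^2\ge2\eta$ and $|1-y|\le4\eta$. The modulus is then at most $e^{-1/(2\eta)}=n^{-1/2}$. Combining this with Lemma~\ref{lem:conf}, \eqref{NH} and $N\eta\le C$, we obtain
\[
\Psi(1)\ge cn^{\omega/2},\qquad\sup_{[0,\delta]}|\Psi|\le1,\qquad
|\Psi(x_\vartheta)|\le\begin{cases}Cn^{1/2},&\vartheta\in[\eta,\pi-\eta],\\ C,&\text{otherwise.}\end{cases}
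\]

By \eqref{Shat} and \eqref{Ahat}, $\Psi(1)\hat\theta(U,V)$ is obtained from the left side of \eqref{res} in two steps. First, restrict the integral to $[\eta,\pi-\eta]$. This changes it by at most $C$, because $|S(1-x_\vartheta)|\le C$. Second, replace $S(1-x_\vartheta)$ by $\hat S(\hat z_\vartheta)$. On the event of Proposition~\ref{prop:circle}, this changes it by at most $Cn^{1/2}\cdot\ell n^{-1/2}$. The last term of \eqref{res} is at most $C$ in modulus. Therefore, with probability at least $1-n^{-B-2}$,
\[
|\hat\theta(U,V)-\theta(U,V)|\le\ell/\Psi(1)\le\ell\,n^{-\omega/2}.
\]
Taking $C_0$ larger than the absolute exponent in $\ell$ proves the theorem.

A union bound over $2p_z\le2n^B$ pairs gives \eqref{unif}. On that event, under the further conditions of the corollary,
\[
|\hat C_{D,\hat\jmath}|\ge\|C_D\|_\infty-r_n\ge\tfrac12\|C_D\|_\infty,\qquad |\hat C_{Y,\hat\jmath}-\beta\hat C_{D,\hat\jmath}|\le(1+|\beta|)r_n .
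\]
Dividing gives the bound for $\hat\beta$. \qed

\subsubsection{Proof of Theorem~\ref{thm:lower}}

Take $(X_i,y_i)$ from Proposition~\ref{prop:prior}, with a constant $\alpha$ so small that the total variation distance is at most $1/3$ for large $n$. Let $\varepsilon_i'$ be independent standard normal variables, and set
\begin{equation}\label{embed}
Z_{i1}=\frac{y_i+\varepsilon_i'}{\sqrt2},\qquad Y_i=\frac{y_i-\varepsilon_i'}{\sqrt2}.
\end{equation}
Let $D_i=Z_{i1}$, and let any other instruments be independent standard normal variables. The transformation is the same under both priors, so it does not increase the total variation distance.

The resulting laws are Gaussian, and the outcome, the treatment and the instruments have variances at most $2$. Assumptions~\ref{as:X} and~\ref{as:YDZ} therefore hold with $B\ge2$. We have
\[
\theta(Z_1,Y)=\frac{\sigma^2-1}2,\qquad\theta(Z_1,D)=\frac{\sigma^2+1}2\ge1 .
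\]
So \eqref{model} holds with $\pi=0$ and $\beta=(\sigma^2-1)/(\sigma^2+1)$. Under $\Pi_0$ we have $\beta=0$. Under $\Pi_1$, $\beta$ equals a fixed number that is at least $(\sigma_1^2-1)/3\ge2cn^{-\omega/2}$, for a suitable $c$.

An estimator cannot be at distance less than $cn^{-\omega/2}$ from both values. Its two error probabilities under the mixtures therefore sum to at least $1-1/3$, and one of them is at least $1/3$. The same argument applies to $\theta(Y,Y)=(\sigma^2+1)/2$. \qed

\subsection{Proofs for Section~\ref{sec:test}}

\subsubsection{Proof of Theorem~\ref{thm:test}}

On the event \eqref{unif}, for every $b\in\R$,
\[
\|(\hat C_Y-b\hat C_D)-(C_Y-bC_D)\|_\infty\le(1+|b|)r_n .
\]
Hence $|M_n-\Delta(P)|\le r_n$. This gives $M_n\le r_n$ on $\mathcal P_0$ and $M_n\ge2r_n$ on $\mathcal P_1(3r_n)$. By Corollary~\ref{cor}, the event has probability at least $1-1/n$. \qed

\subsubsection{Proof of Theorem~\ref{thm:testlower}}

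Apply Proposition~\ref{prop:prior} with $\alpha=\alpha_n=C_2\rho_nn^{\omega/2}\to0$, where $C_2$ is a constant large enough that $\sigma_1^2-1\ge3\rho_n$. Define $Z_{i1}$ and $Y_i$ by \eqref{embed}. Let the other instruments be independent standard normal variables, and let $D_i$ be $Z_{i2}$ plus independent standard normal noise. These laws are Gaussian and belong to $\mathcal P$. With $t=(\sigma^2-1)/2$,
\[
C_Y=(t,0,0,\dots)^\top,\qquad C_D=(0,1,0,\dots)^\top .
\]
Under $\Pi_0$ we have $t=0$, and \eqref{model} holds with $\beta=0$ and $\pi=0$. Under $\Pi_1$ we have $0<t\le1/4$, so
\[
\Delta=\inf_{b\in\R}\frac{\max(t,|b|)}{1+|b|}=\frac t{1+t}\ge\frac{\sigma_1^2-1}3\ge\rho_n .
\]
Thus $\Pi_0$ is supported on $\mathcal P_0$ and $\Pi_1$ on $\mathcal P_1(\rho_n)$. For any test,
\[
\inf_{P\in\mathcal P_1(\rho_n)}\E_P\phi_n-\sup_{P\in\mathcal P_0}\E_P\phi_n
\]
is at most the total variation distance between the two mixtures. That distance is at most $C\alpha_n+o(1)$, which tends to zero. \qed

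\end{document}
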